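\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\DBZ}{\mathbb D_{\rm BZ}}
\newcommand{\DST}{\mathbb D_{\rm ST}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\sB}{\mathscr B}
\newcommand{\sC}{\mathscr C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
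\newcommand{\fn}{\mathfrak n}
\newcommand{\oB}{\overline B}
\newcommand{\oN}{\overline N}
\newcommand{\ho}{\mathbin{\widehat\otimes}}
\newcommand{\la}{{\rm la}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\RHom}{R\underline{\rm Hom}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\cind}{\text{\rm c-Ind}}
\newcommand{\sind}{\mathcal S\text{\rm -Ind}}
\newcommand{\Kos}{{\rm Kos}}
\newcommand{\pr}{{\rm pr}}

\begin{document}
\title[Locally analytic Bernstein-Zelevinsky duality]{Locally analytic Bernstein-Zelevinsky duality for arbitrary weights and for cuspidal representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Bernstein-Zelevinsky duality for locally analytic representations of split $p$-adic reductive groups, using rapidly decreasing functions in place of compactly supported ones. We compute the duals of the principal series of all weights and of cuspidal admissible representations. For $\GL_2(\Q_p)$ we obtain admissibility of the dual and biduality for all admissible representations of finite length. The compactly supported version does not preserve admissibility, and we determine the principal series for which it fails.
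\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $G$ be a split reductive group over a finite extension of $\Q_p$, of rank $d$ and with center of rank $d_Z$. The aim of this paper is to extend Bernstein-Zelevinsky duality for locally analytic representations of $G$ to arbitrary weights, and to representations that do not come from parabolic induction.

\subsection{Motivation}
For smooth complex representations, Bernstein proved that $R\Hom_G(-,\cC_c^{\rm sm}(G))$ is an involution on complexes of finite length. It exchanges induction from opposite parabolics, and it is the contragredient, up to shift, on cuspidal representations \cite[\S IV.5]{Ber}. A locally analytic counterpart is expected in the categorical $p$-adic Langlands program \cite[Rem.~6.2.22]{EGH}. Strauch and Wu \cite{SW} introduced the candidate
\[\DBZ(V)=\RHom_G(V,\cC_c^{\la}(G))\]
and computed it for principal series of integral weight. Representations coming from Drinfeld spaces are studied by Li, Su and Wu in \cite{LSW}. General weights were left open, even for ${\rm SL}_2$, because of $p$-adic Liouville numbers \cite[Rem.~1.11]{SW}.

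We show that this obstruction is real, and that a change of kernel removes it. Let $\cS(G)$ be the space of continuous functions $f$ on $G$ such that $|f(g)|\,\|g\|^c\to0$ at infinity for every $c$. We put
\[\D(V)=\RHom_G(V,\cS(G))^{R\la},\]
where $R\la$ denotes derived locally analytic vectors. There is a natural map $\DBZ(V)^{R\la}\to\D(V)$.

\subsection{Duality for principal series}
Let $B,\oB$ be opposite Borel subgroups. Let $\cO^B$ be the category of $(\fg,B)$-modules which are finitely generated over $U(\fg)$ and are unions of finite-dimensional locally analytic representations of $B$. There is no condition on the weights. Write $\cF_B^G$ for the Orlik-Strauch functor on $\cO^B$, and $M^*\in\cO^{\oB}$ for the restricted dual of $M$.

\begin{thm}[Theorem \ref{thmPS}]\label{introPS}
For every $M\in\cO^B$ we have
\[\D(\cF_B^G(M))\simeq\cF_{\oB}^G(M^*)[-d].\]
The functor $\D$ is an involution of the thick subcategory generated by these representations.
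\end{thm}

Recall that $a\in\overline\Q_p$ is \emph{of positive type} if there is $C$ with $|a-n|\ge C^{-n}$ for all integers $n\ge1$, $n\ne a$. Integers are of positive type. The number $\sum_kp^{n_k}$, where $n_1=1$ and $n_{k+1}=kp^{n_k}$, is not.

\begin{thm}[Theorem \ref{thmLiouville}]\label{introLiouville}
Let $\chi$ be a character of weight $\lambda$. Then $\DBZ(\Ind_B^G\chi)[d]$ is a dense subrepresentation of $\D(\Ind_B^G\chi)[d]$. It is admissible if and only if the two are equal, and this happens if and only if $-\langle\lambda,\alpha^\vee\rangle$ is of positive type for every positive root $\alpha$.
\end{thm}

For integral $\lambda$ this gives a proof of the duality of \cite{SW} without $\widehat{\mathcal D}$-modules. For Liouville weights it gives a negative answer to the question of \cite[Rem.~1.11]{SW} (Remark \ref{remSW}).

\subsection{Duality for cuspidal representations}
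We call an admissible representation \emph{cuspidal} if its derived Jacquet modules have no finite slope part (Definition \ref{defcusp}). The role of the contragredient is played by the Schneider-Teitelbaum dual $\DST(V)=(V^\vee)^{R\la}$ of \cite{ST05}.

\begin{thm}[Theorem \ref{thmcusp}]\label{introcusp}
If $V$ is admissible and cuspidal and has a central character, then $\D(V)\simeq\DST(V)[-d_Z]$.
\end{thm}

We do not assume that $V$ is finitely presented, or even finitely generated, over $G$. For $\GL_2(\Q_p)$ we show that Theorems \ref{introPS} and \ref{introcusp} account for all irreducible representations.

\begin{thm}[Theorems \ref{thmGL2} and \ref{thmLL}]\label{introGL2}
Let $G=\GL_2(\Q_p)$.
\begin{enumerate}
\item For every admissible locally analytic representation $V$ of finite length, $\D(V)$ is a bounded complex with admissible cohomology, and $V\to\D\D(V)$ is an isomorphism.
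\item Let $\Pi(\rho)$ be the Banach representation attached by the $p$-adic local Langlands correspondence to a non-trianguline $\rho$, and let $\varepsilon$ be the cyclotomic character. Then
\[\D(\Pi(\rho)^{\la})\simeq\Pi(\rho^\vee\otimes\varepsilon)^{\la}[-2].\]
\end{enumerate}
\end{thm}

\begin{rem}
We do not prove (1) for other groups. Nor do we prove that the cohomology of $\D(V)$ in (1) has finite length.
\end{rem}

\subsection{Construction and proof}
As in \cite{SW}, we start by dualizing a resolution of Kohlhaase-Schraen \cite{KS}. The result is a Koszul complex of Hecke operators, built from a Banach completion of $M$. With compact supports it resolves a space of functions whose Taylor coefficients satisfy a growth condition. Comparing this condition with convergence amounts to bounding the inverse of the Shapovalov form, which gives Theorem \ref{introLiouville}. With rapid decrease the growth condition disappears, and the complex resolves a space of $C^\infty$ functions. This gives Theorem \ref{introPS}.

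For a cuspidal $V$ we have no resolution. Instead, $\D(V)$ and $\DST(V)$ are computed by cochains on a Weyl chamber, with and without a decay condition. Far from a wall, the coefficient system is a small perturbation of one given by a Jacquet module, and cuspidality makes the decay condition irrelevant.

\begin{rem}
The degeneration of stabilizers used here is the one underlying the description of the smooth duality by the wonderful compactification \cite{BBK}. Homological algebra with Schwartz functions appears for complex coefficients in \cite{Mey}. The description of completed inductions by differentiable functions goes back to Amice-V\'elu and Vishik, and to \cite{BB} for $\GL_2(\Q_p)$. The relevance of positive type was found in \cite{BiB} and \cite[Example 3.14]{SW}. For finite slope Jacquet modules and their derived versions see \cite{Eme,Lee}.
\end{rem}

\subsection{Overview}
\S\ref{secprelim} contains preliminaries. We prove Theorem \ref{introPS} in \S\ref{secPS}, Theorem \ref{introLiouville} in \S\ref{secLiouville}, Theorem \ref{introcusp} in \S\ref{seccusp} and Theorem \ref{introGL2} in \S\ref{secGL2}.

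\subsection{Notation and convention}
The group $G$ is the group of $F$-points of a split connected reductive group over $\cO_F$, where $F/\Q_p$ is finite, and $K$ is its group of $\cO_F$-points. Write $B=TN$, $\oB=T\oN$ and $T_0=T\cap K$. Analyticity and dimensions are over $\Q_p$. The coefficient field $E$ is a large finite extension of $\Q_p$, and $\fg,\fb,\fn,\dots$ are the Lie algebras tensored with $E$. We fix a faithful representation over $\cO_F$, let $\|g\|$ be the largest absolute value of an entry of $g^{\pm1}$, and put $\ell(g)=1+\log\|g\|$. The letter $C$ denotes constants that may change from line to line.

Derived functors are taken in solid $E$-vector spaces, and $(-)^\vee$ is the dual. We use the following facts from \cite{RR22,RR23} freely.
\begin{itemize}
\item A complex of Fr\'echet spaces is exact if and only if it is exact as a complex of vector spaces. On Fr\'echet spaces the solid tensor product is $\ho$, and it is exact. Countable limits of Fr\'echet spaces with dense transition maps are derived limits and commute with $\ho$.
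\item $\RHom(W,Y)=W^\vee\ho Y$ if $W$ is Smith or of compact type and $Y$ is Fr\'echet. For $W$ Smith this also holds for $Y$ of compact type.
\item For a compact $p$-adic Lie group $J$ acting on a Fr\'echet space $Y$, continuous cochains compute $R\Gamma(J,Y)$. For any solid $Y$ we have Poincar\'e duality $R\Gamma(J,Y)=\det({\rm Lie}\,J)^{-1}\otimes^L_JY[-\dim J]$.
\item $R\la$ is right adjoint to the inclusion of locally analytic representations. For $Y$ Fr\'echet, $Y^{R\la}=\varinjlim_hR\Gamma(K,Y\ho\cC^h(K))$, where $\cC^h(K)$ is the Banach space of $h$-analytic functions.
\end{itemize}

\section{Completions and duality functors}\label{secprelim}
In this section we record some consequences of Lazard's resolution and define the duality functors.

\subsection{Lazard's resolution}
Fix $r\in(1/p,1)\cap p^{\Q}$. Let $H$ be a uniform pro-$p$ group with ordered basis $(h_i)$, and put $\mathbf b^\alpha=\prod(h_i-1)^{\alpha_i}$. Let $D_r(H)$ be the Banach algebra of \cite[\S4]{ST03}, with norm $\|\sum c_\alpha\mathbf b^\alpha\|=\sup|c_\alpha|r^{|\alpha|}$. The norm does not depend on the basis, and homomorphisms of uniform groups induce contractive maps. A Banach representation is \emph{of class $H$} if the action extends to $D_r(H)$. This holds if $\|h-1\|\le r$ for all $h\in H$. If $H$ is open and normal in a compact group $J$, put $D(J;H)=E[J]\otimes_{E[H]}D_r(H)$.

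We write $\cC^\infty$ for infinitely differentiable functions in the sense of divided differences. They satisfy Taylor's formula, uniformly on compact sets. On $\Z_p^n$ they are the functions whose Mahler coefficients decrease faster than any power of $|\alpha|$ \cite{Glo}.

\begin{thm}[{\cite[V.2.2.2]{Laz}, see also \cite[Thm.~5.7, 5.8]{RR22}}]\label{thmLazard}
There is a resolution $P_\bullet\to\Z_p$ of length $\dim H$ by finite free $\Z_p[[H]]$-modules, with bases $(e_i)$, which has a continuous $\Z_p$-linear contracting homotopy with the following property. The coefficient of $\mathbf b^\beta e_j$ in the image of $\mathbf b^\alpha e_i$ has valuation at least $|\alpha|-|\beta|-1$.
\end{thm}

\begin{lemma}\label{lemLazard}
\begin{enumerate}
\item $D_r(H)\otimes_HP_\bullet\to E$ has a contracting homotopy of norm at most $p$. If $Y$ is of class $H$, then $D_r(H)\otimes_H^LY=Y$.
\item For a compact $p$-adic Lie group $J$ and a Fr\'echet space $Y$ we have $R\Gamma(J,\cC^\infty(J)\ho Y)=Y$. Moreover $\cC^\infty(K)^{R\la}=\cC^{\la}(K)$.
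\end{enumerate}
\end{lemma}
\begin{proof}
(1) The bound follows from Theorem \ref{thmLazard}. The coproduct and antipode of $D_r(H)$ are bounded, so $h\otimes y\mapsto h\otimes hy$ identifies the action on the first factor of $D_r(H)\ho Y$ with the diagonal action. This gives the second claim.

(2) We may assume $J$ uniform. By Theorem \ref{thmLazard} the transposed homotopy preserves rapid decrease of Mahler coefficients, which proves the first claim. The action of $K$ on $\cC^h(K)$ is locally analytic in operator norm, so it can be untwisted on $\cC^\infty(K)\ho\cC^h(K)$ as in (1). The cohomology of this space is therefore $\cC^h(K)$.
\end{proof}

\begin{lemma}\label{lemperturb}
Let $(Y^\bullet,\partial)$ be a complex of Banach spaces which is exact in degrees $q$ and $q+1$. Then every differential $\partial'$ sufficiently close to $\partial$ in norm is exact in degree $q$.
\end{lemma}
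\begin{proof}
By the open mapping theorem there is $\kappa\ge1$ such that a cocycle $y$ in these degrees has a primitive of norm at most $\kappa|y|$. Suppose that $\|\partial-\partial'\|\le\delta<\kappa^{-1}$ and $\partial'y=0$. Then $\partial y=\partial y_1$ with $|y_1|\le\kappa\delta|y|$, and $y-y_1=\partial x$ with $|x|\le\kappa|y|$. Thus $|y-\partial'x|\le\kappa\delta|y|$, and we iterate.
\end{proof}

\subsection{Admissible representations}
Let $V$ be an admissible locally analytic representation of $G$. For a uniform open subgroup $H$ put $V_H^\vee=D_r(H)\otimes_{D(H)}V^\vee$. This is a Banach space, and $V^\vee=\varprojlim_HV_H^\vee$ with dense transition maps.

\begin{lemma}\label{lemradius}
\begin{enumerate}
\item $D(J;H)\otimes_J^LV^\vee=V_H^\vee$.
\item Let $H_1\subset H_2$ be uniform open subgroups normalized by a compact subgroup $Q$. Suppose that the $H_i\cap Q$ are uniform, and that there is a uniform subgroup $R$ such that ordered bases of $H_i\cap Q$ and of $R$ together form an ordered basis of $H_i$, for $i=1,2$. If $Y$ is a representation of $Q$ of class $H_2\cap Q$, then
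\[R\Gamma(Q,V_{H_1}^\vee\ho Y)\xrightarrow{\sim}R\Gamma(Q,V_{H_2}^\vee\ho Y).\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may take $J=H$. Write $V^\vee=\varprojlim V^\vee_{r'}$ with $V^\vee_{r'}$ finite over $D_{r'}(H)$ and $r'\to1$. Lemma \ref{lemLazard} for $r'$ gives $D_r(H)\otimes_H^LD_{r'}(H)=D_r(H)$, and $D_r(H)$ is flat over $D_{r'}(H)$ \cite[Thm.~4.9]{ST03}. Using a free resolution we get $D_r(H)\otimes^L_HV^\vee_{r'}=V_H^\vee$. As $P_\bullet$ is finite, we can pass to the limit.

(2) Put $J=QR=QH_i$. As a left $Q$-module, $D(J;H_i)=D(Q;H_i\cap Q)\ho D_r(R)$. By Poincar\'e duality and Lemma \ref{lemLazard}, $R\Gamma(Q,D(J;H_i)\ho Y)$ is $D_r(R)\ho Y[-\dim Q]$ for both values of $i$. Apply $-\otimes_J^LV^\vee$ and use (1).
\end{proof}

\subsection{The duality functors}
\begin{dfn}
For a complex $V$ of solid locally analytic representations, put $\D^\infty(V)=\RHom_G(V,\cS(G))$, formed with right translations. The group $G$ acts on it by left translations. Put $\D(V)=\D^\infty(V)^{R\la}$ and $\DST(V)=(V^\vee)^{R\la}$.
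\end{dfn}

For admissible $V$, the functor $\DST$ is the duality of Schneider-Teitelbaum \cite[\S4.2]{RR23}:
\begin{equation}\label{eqST}
H^i(\DST V)^\vee=\Ext_{D(K)}^{\dim G-i}(V^\vee,D(K)).
\end{equation}
It is an involution on bounded complexes with admissible cohomology, and $\DST(-)[\dim G/B]$ permutes the principal series \cite[\S4, \S6]{ST05}.

Both $\Hom_G(V_1,\D V_2)=\Hom_{G\times G}(V_1\otimes V_2,\cS(G))$ and $\Hom_G(V_1,\DST V_2)$ are symmetric in $V_1,V_2$. In particular there is a natural map $\eta_V:V\to\D\D V$.

\begin{lemma}\label{lembidual}
Let $V$ be admissible. If $\D\D V$ is isomorphic to $V$, then $\eta_V$ is an isomorphism.
\end{lemma}
\begin{proof}
We have $V\simeq\D W$ with $W=\D V$, and $\D(\eta_W)\circ\eta_{\D W}={\rm id}$. So $\eta_V$ is a split injection from $V$ to a copy of $V$. It is bijective because the modules $V_H^\vee$ are noetherian.
\end{proof}

For a Banach representation $\cW$ of a compact open subgroup $I$, let $\sind_I^G\cW\supset\cind_I^G\cW$ be the Fr\'echet space of sums $\sum_{g\in G/I}[g,w_g]$ with $|w_g|\,\|g\|^c\to0$ for all $c$. As an $I$-module, $\cS(G)$ is coinduced from $\cS(G/I)$. Hence
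\begin{equation}\label{eqdualind}
\D^\infty(\cind_I^G\cW^\vee)=\RHom(\cW^\vee,\cS(G/I))=\sind_I^G\cW.
\end{equation}
Likewise $\DBZ(\cind_I^G\cW^\vee)=\cind_I^G\cW$ \cite[Thm.~5.3]{SW}, and the natural map is the inclusion.

\section{Principal series}\label{secPS}
In this section we compute the Koszul complexes of Kohlhaase-Schraen for both $\cind$ and $\sind$, and deduce Theorem \ref{introPS}.

\subsection{Completions of modules}
Choose $t_1,\dots,t_d\in T$ which form a basis of $T/T_0$ and satisfy $|\alpha(t_i)|\le|p|$ for all positive roots $\alpha$. Put $t=t_1\cdots t_d$. For $M\in\cO^B$, let $M_s$ be the part of $M$ on which the eigenvalues of $t^{-1}$ have valuation $s$. Each $M_{\le s}$ is finite-dimensional and $B$-stable. Put $M^*=\bigoplus M_s^\vee\in\cO^{\oB}$ and $\widehat M=\prod M_s$, and let $\pr_s:\widehat M\to M_{\le s}$ be the projection. Both $\fg$ and $\oB$ act on $\widehat M$.

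The Orlik-Strauch representation (see \cite{AgS} for this generality) and its differentiable analog are
\[\cF_{\oB}^G(M^*)=\Hom_{(\fg,\oB)}(M^*,\cC^{\la}(G)),\qquad\cF^\infty(M^*)=\Hom_{(\fg,\oB)}(M^*,\cC^\infty(G)).\]
The first is admissible and exact in $M$, and the second is a Fr\'echet space. We view their elements as functions $f:G\to\widehat M$ with
\[f(g\bar b)=\bar b^{-1}f(g)\quad(\bar b\in\oB),\qquad R_xf=-xf\quad(x\in\fg),\]
where $R_x$ is the derivative along right translation.

For $m$ large put $\fh=p^{m-2}{\rm Lie}(K)\otimes_{\Z_p}\cO_E$ and $I=T_0\exp(p^m{\rm Lie}(K))$, where ${\rm Lie}(K)$ is the integral Lie algebra. Thus $I=N_IT_0\oN_I$. Take a graded $T_0$-stable lattice in a subspace $M_{\le s}$ that generates $M$, and let $M^\circ$ be the $U(\fh)$-module it generates. For $m$ large the chosen lattice is $\fh\cap\fb$-stable, so it generates $M^\circ$ over $U(\fh\cap\overline\fn)$. Hence $M^\circ$ is a direct sum of lattices in the $M_s$.

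\begin{dfn}
Let $|\cdot|_\natural$ be the norm on $M$ defined by $M^\circ$, and let $|\cdot|_\sharp$ be the dual of the norm $|\cdot|_\natural$ on $M^*$. Let $M_\natural,M_\sharp$ be the completions. We call $M_\natural$, $M_\sharp$ and the Smith space $(M^*_\natural)^\vee$ the \emph{models} of $M$.
\end{dfn}

We have continuous inclusions $M_\natural\subset M_\sharp\subset(M^*_\natural)^\vee\subset\widehat M$, because the unit ball of $|\cdot|_\sharp$ is $\fh$-stable. For $m$ large, the exponential series and the action of $T_0$ define an isometric action of $I$ on each model. The $t_i^{-1}$ act by bounded operators. The description of $M^\circ$ by monomials in $\fh\cap\overline\fn$, and that for $M^*$, give constants $0<a\le b<1$ such that for both norms
\begin{equation}\label{eqcontract}
C^{-1}a^s|w|\le|t^{-1}w|\le Cb^s|w|\qquad(w\in M_s).
\end{equation}
For a model $\cW$ put $\cW^\dagger=\bigcup_kt^k\cW$. By \eqref{eqcontract}, this is the set of $(w_s)\in\widehat M$ such that $|w_s|$ grows at most exponentially. In particular $M_\sharp$ and $(M_\natural^*)^\vee$ have the same $\cW^\dagger$.

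\subsection{The Koszul complexes}
Let $\cW$ be a model, and assume that it is Banach whenever $\sind$ occurs. As in \cite{KS} and \cite[\S2]{SW}, the formulas
\[U_i[g,w]=\sum_{n\in N_I/t_iN_It_i^{-1}}[gnt_i,t_i^{-1}n^{-1}w]\]
define commuting $G$-endomorphisms of $\cind_I^G\cW$ and of $\sind_I^G\cW$. Put $U=U_1\cdots U_d$. We write $\Kos(-)$ for the Koszul complex of the $U_i-1$, in degrees $[-d,0]$. Note that $U-1$ is null-homotopic on it.

Let $\Phi:\cind_I^G\cW\to\cF_{\oB}^G(M^*)$ be the $G$-map sending $[1,w]$ to the function $i\bar b\mapsto\bar b^{-1}i^{-1}w$, supported on $I\oB$. It satisfies $\Phi U_i=\Phi$. Let $\cA_k\subset\cind_I^G\cW$ be the span of the $[g,w]$ with $g\in Kt^kI$.

\begin{lemma}\label{lemtelescope}
$\Kos(\cind_I^G\cW)$ is quasi-isomorphic, compatibly with $\Phi$, to the cone of $1-U$ on $\bigoplus_{k\ge0}\cA_k$. The same holds for $\sind$, with $\bigoplus\cA_k$ replaced by the space of sequences whose norms are $O(\epsilon^k)$ for all $\epsilon>0$.
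\end{lemma}
\begin{proof}
For $\mathbf k\in\mathbb N^d$ put $t^{\mathbf k}=\prod t_i^{k_i}$, and define $\cA_{\mathbf k}$ using $Kt^{\mathbf k}I$. These double cosets are disjoint, and $U_i\cA_{\mathbf k}\subset\cA_{\mathbf k+e_i}$.

We first show that the quotient by the (completed) sum of the $\cA_{\mathbf k}$ has acyclic Koszul complex. For $g\in G$ and $n\in N_I$ write $gn=\gamma\lambda\bar n\in KT\oN$. Then $gnt^k=\gamma\lambda t^k(t^{-k}\bar nt^k)$ lies in some $Kt^{\mathbf k}I$ once $k\ge C\ell(g)$. So on the quotient, $\sum_kU^k[g,w]$ is a finite sum, of norm at most $C^{\ell(g)}|w|$, supported where $\ell\le C\ell(g)$. Thus $1-U$ is invertible on the quotient in both versions, as required.

The Koszul complex of $\bigoplus\cA_{\mathbf k}$ is the cubical chain complex of $\mathbb R_{\ge0}^d$, where a cell $[\mathbf a,\mathbf b]$ has coefficients $\cA_{\mathbf a}$. The cone in the statement is the analogous complex of $\mathbb R_{\ge0}$. By the acyclic carrier theorem, there are chain maps over $\Z$ between these two cell complexes, carried by $[\mathbf a,\mathbf b]\mapsto[\max\mathbf a,\max\mathbf b]$ and by $[k,k']\mapsto[k\mathbf 1,k'\mathbf 1]$. Their composites are homotopic to the identity, by homotopies carried by $[\mathbf a,(\max\mathbf b)\mathbf 1]$ and $[k,k']$. None of these maps decreases lower corners, so they lift to our coefficients by inserting monomials in the $U_i$. The lifts increase $\max\mathbf a$ by at most one and have norm at most $C^{1+\max\mathbf a}$ on $\cA_{\mathbf a}$. So they are continuous in both versions.
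\end{proof}

Put $N_k=t^kN_It^{-k}$. For $k$ at least some $k_0$ we have $K\cap t^kIt^{-k}=N_k(K\cap\oB)$. We may discard the terms with $k<k_0$ in Lemma \ref{lemtelescope}. Choose a set $\Omega\subset K$ of representatives for $G/\oB$ which is a finite union of cosets $\gamma N_{k_0}$. Then $Kt^kI/I$ is in bijection with $\Omega/N_k$, and the corresponding functions have disjoint supports. So $\Phi$ embeds $\cA_k$ in $\cF_{\oB}^G(M^*)$, the map $U:\cA_k\to\cA_{k+1}$ becomes the inclusion, and the norm of $\cA_k$ becomes
\[\|f\|_k=\sup_{\gamma\in\Omega}|f(\gamma t^k)|_{\cW}.\]

\begin{prop}\label{propcompact}
$\Kos(\cind_I^G\cW)$ is a resolution of $\cI(\cW):=\varinjlim\cA_k$, which is a dense subrepresentation of $\cF_{\oB}^G(M^*)$. The two are equal if and only if $\cW^\dagger=M_\sharp^\dagger$.
\end{prop}
\begin{proof}
The complex resolves $\cI(\cW)$ by Lemma \ref{lemtelescope}. Take first $\cW=(M_\natural^*)^\vee$. Let $f$ run through a bounded subset of $\cF_{\oB}^G(M^*)$. The pairings of $f$ with the generators of $M^*$ have a common radius of analyticity. Hence for $k$ large, $f(\gamma t^k)$ is bounded on $(M^*)^\circ$, and $f(\gamma t^kn)=n^{-1}f(\gamma t^k)$ for $n\in N_I$ by Taylor expansion. So the set is bounded in $\cA_k$. It follows that $\cI(\cW)=\cF_{\oB}^G(M^*)$, also as solid spaces.

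If $\cW^\dagger=M_\sharp^\dagger$, the two norms on $M_s$ differ by at most an exponential factor, and the systems $(\cA_k)$ are cofinal in each other by \eqref{eqcontract}. Conversely, $\cW^\dagger$ is the set of values at $1$ of the elements of $\cI(\cW)$. Density holds because $M$ is dense in $M_\sharp$.
\end{proof}

The next proposition shows that with rapid decrease the choice of model does not matter.

\begin{prop}\label{propSchwartz}
For $\cW=M_\natural$ or $M_\sharp$, the map $\Phi$ extends to a quasi-isomorphism $\Kos(\sind_I^G\cW)\to\cF^\infty(M^*)$.
\end{prop}
\begin{proof}
The function $\pr_s\Phi[g,w]$ on $K$ is analytic on balls of radius $C^{-\ell(g)}$, with analytic norm at most $C^{\ell(g)}|w|$. So each of its $\cC^\infty$-seminorms is at most $C^{\ell(g)}|w|$, with $C$ depending on the seminorm. Thus $\Phi$ extends.

Call a sequence \emph{negligible} if it is $O(\epsilon^k)$ for every $\epsilon>0$; a sequence $g_k\in\cA_k$ is measured by $\|g_k\|_k$. The map $1-U$ is injective on sequences. By Lemma \ref{lemtelescope} it remains to prove the following.
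\begin{enumerate}
\item[(a)] Every $f\in\cF^\infty(M^*)$ is the sum of a negligible sequence.
\item[(b)] If $(g_k)$ is negligible and $\sum g_k=0$, then the partial sums $h_k=\sum_{j\le k}g_j$ are negligible.
\end{enumerate}
Choose positive numbers $\epsilon_s$ decreasing to $0$ such that $t^{-1}$ has norm at most $\epsilon_s$ on $M_{>s}$.

For (a), we claim that for fixed $s$, uniformly in $\gamma\in\Omega$ and $n\in N_I$,
\begin{equation}\label{eqTaylor}
\pr_sf(\gamma t^kn)=n^{-1}\pr_sf(\gamma t^k)+O(\epsilon_s^k).
\end{equation}
Put $n'=t^knt^{-k}$, which is at distance $O(p^{-k})$ from $1$. Given $j$, Taylor's formula and the equations $R_xf=-xf$ show that for $s'$ large
\[\pr_sf(\gamma n')=\pr_s(n'^{-1}\pr_{s'}f(\gamma))+O(p^{-jk}).\]
Apply $t^{-k}$, with $j$ so large that the error becomes $O(\epsilon_s^k)$. Since
\begin{equation}\label{eqhigh}
(\pr_{s'}-\pr_s)f(\gamma t^k)=t^{-k}(\pr_{s'}-\pr_s)f(\gamma)=O(\epsilon_s^k),
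\end{equation}
we obtain \eqref{eqTaylor}.

Choose representatives for $\Omega/N_k$ and put $f_{k,s}=\sum_{\gamma\in\Omega/N_k}\Phi[\gamma t^k,\pr_sf(\gamma t^k)]\in\cA_k$. By \eqref{eqTaylor} and \eqref{eqhigh}, for all $\gamma\in\Omega$ and $s'\in\{s,s+1\}$,
\[f_{k,s}(\gamma t^k)=\pr_sf(\gamma t^k)+O(\epsilon_s^k),\qquad\|f_{k+1,s'}-f_{k,s}\|_{k+1}=O(\epsilon_s^k).\]
Let $s(k)\to\infty$ by steps $0$ or $1$, so slowly that the implied constants for $s=s(k)$ are $O(2^k)$. By the second estimate the successive differences of $f_{k,s(k)}$ are negligible. By the first, and since $t$ is bounded on each $M_{\le s}$, the limit of $f_{k,s(k)}$ is $f$.

For (b), fix $s$. We have
\[\pr_sh_k(\gamma t^{k+1})=-\sum_{j>k}t^{j-k-1}\pr_sg_j(\gamma t^j),\]
so the supremum $\delta_k$ of its norm over $\gamma$ is negligible. From
\[\|h_{k+1}\|_{k+1}\le\max(\|g_{k+1}\|_{k+1},\ \delta_k,\ \epsilon_s\|h_k\|_k)\]
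we get $\|h_k\|_k=O(\epsilon_s^k)$. This holds for every $s$.
\end{proof}

\subsection{The duality}
\begin{lemma}\label{lemRla}
$\cF^\infty(M^*)^{R\la}=\cF_{\oB}^G(M^*)$.
\end{lemma}
\begin{proof}
The ring $U(\fh)$ is noetherian, so $M\mapsto M_\natural$ preserves a given short exact sequence for $m$ large. By Proposition \ref{propSchwartz}, $\cF^\infty$ is exact. Resolving $M^*$, we reduce to the case $M^*=U(\fg)\otimes_{U(\overline\fb)}W$ with $W$ a finite-dimensional representation of $\oB$. Since $K=\Omega\times(K\cap\oB)$, Lemma \ref{lemLazard}(2) gives
\[\cF^\infty(M^*)=R\Gamma(K\cap\oB,\cC^\infty(K)\otimes W^\vee).\]
The same formula holds with $\cC^{\la}$, as locally analytic functions on a compact group are acyclic. Finally $R\la$ commutes with $R\Gamma(K\cap\oB,-)$ by Theorem \ref{thmLazard}, and $\cC^\infty(K)^{R\la}=\cC^{\la}(K)$.
\end{proof}

\begin{thm}\label{thmPS}
For $M\in\cO^B$ and $V=\cF_B^G(M)$ we have
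\[\DBZ(V)\simeq\cI(M_\natural)[-d],\qquad\D^\infty(V)\simeq\cF^\infty(M^*)[-d],\qquad\D(V)\simeq\cF_{\oB}^G(M^*)[-d],\]
and the natural maps are the inclusions. The functor $\D$ preserves the thick subcategory generated by these $V$, and $\eta$ is an isomorphism on it.
\end{thm}
\begin{proof}
Proposition \ref{propcompact}, with $B$ and $\oB$ exchanged, gives $V\simeq\Kos(\cind_I^GM_\natural^\vee)$ for the Hecke operators of the $t_i^{-1}$. Their transposes are the $U_i$ \cite[Lem.~3.18]{SW}. By \eqref{eqdualind} and the self-duality of Koszul complexes,
\[\DBZ(V)=\Kos(\cind_I^GM_\natural)[-d],\qquad\D^\infty(V)=\Kos(\sind_I^GM_\natural)[-d].\]
Apply Propositions \ref{propcompact} and \ref{propSchwartz} and Lemma \ref{lemRla}. The last assertion follows from Lemma \ref{lembidual}, since $B$ and $\oB$ are conjugate and $M^{**}=M$.
\end{proof}

\section{Liouville weights}\label{secLiouville}
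We now compare $\DBZ$ with $\D$. Call $M\in\cO^B$ \emph{good} if $M_\natural^\dagger=M_\sharp^\dagger$, that is, if $|w|_\natural\le C^{|s|+1}|w|_\sharp$ for $w\in M_s$. Changing $m$ or the generating lattices changes the norms by exponential factors, so this notion is intrinsic.

\begin{lemma}\label{lemgood}
If $M$ is good and $W$ is a finite-dimensional algebraic representation, then every subquotient of $M\otimes W$ is good.
\end{lemma}
\begin{proof}
Any two finitely generated $U(\fh)$-lattices are commensurable. Such lattices are preserved by passing to submodules and quotients, and by tensoring with an $\fh$-stable lattice of $W$. So $|\cdot|_\natural$ is compatible with these operations up to equivalence. By duality the same holds for $|\cdot|_\sharp$.
\end{proof}

Choose a Chevalley basis $e_\alpha,f_\alpha,h_\alpha$ of the derived algebra of $\fg$. Let $v_\mu$ generate the Verma module of highest weight $\mu$. For $\nu\ne0$ a sum of positive roots, of height $|\nu|$, define the Shapovalov matrix by
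\[e^{(\mathbf a)}f^{\mathbf b}v_\mu=S_\nu(\mu)_{\mathbf a\mathbf b}\,v_\mu.\]
Here $f^{\mathbf b}=\prod f_\alpha^{b_\alpha}$ and $e^{(\mathbf a)}=\prod e_\alpha^{a_\alpha}/a_\alpha!$ run over the monomials of weight $-\nu$ and $\nu$. The operators $({\rm ad}\,e_\alpha)^a/a!$ preserve the enveloping ring of the Chevalley lattice. So the entries lie in the polynomial ring $\Z[h]$ on the simple coroots.

We use the following standard facts \cite[\S\S5.8--5.13]{Hum}. The entry $S_{\mathbf a\mathbf b}$ has degree at most $\min(|\mathbf a|,|\mathbf b|)$. If $|\mathbf a|=|\mathbf b|$, its part of degree $|\mathbf a|$ is $\delta_{\mathbf a\mathbf b}\prod h_\alpha^{a_\alpha}$. With $\mathcal P$ the Kostant partition function and $\varrho$ the half sum of the positive roots,
\[\det S_\nu(\mu)=\prod_{\alpha>0}\prod_{n\ge1}(\langle\mu+\varrho,\alpha^\vee\rangle-n)^{\mathcal P(\nu-n\alpha)}.\]
Let $\Delta_\nu$ be the product of the distinct linear factors that occur. The next lemma is an integral form of the known fact that $S_\nu^{-1}$ has simple poles \cite{Ost}.

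\begin{lemma}\label{lemShap}
The entries of $\Delta_\nu S_\nu^{-1}$ lie in $\Z[h]$ and have degree at most $C|\nu|$.
\end{lemma}
\begin{proof}
On the hyperplane $\langle\mu+\varrho,\alpha^\vee\rangle=n$, the radical contains the Verma module of weight $\mu-n\alpha$. So the corank of $S_\nu$ there is at least $\mathcal P(\nu-n\alpha)$, which is the order of vanishing of the determinant. By the theory of elementary divisors the pole is simple. Hence the entries are polynomials. They are integral by Gauss's lemma, as the linear factors are primitive. The degree properties above show that $S_\nu(x\mu)^{-1}$ stays bounded as the real number $x$ tends to infinity, for regular real $\mu$. So the degrees are at most $\deg\Delta_\nu\le C|\nu|$.
\end{proof}

\begin{thm}\label{thmLiouville}
Let $\chi:T\to E^\times$ be a continuous character of weight $\lambda$. Then $\DBZ(\Ind_B^G\chi)[d]$ is a dense subrepresentation of $\D(\Ind_B^G\chi)[d]$, and the following are equivalent.
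\begin{enumerate}
\item $\DBZ(\Ind_B^G\chi)[d]$ is admissible.
\item $\DBZ(\Ind_B^G\chi)=\D(\Ind_B^G\chi)$.
\item $-\langle\lambda,\alpha^\vee\rangle$ is of positive type for every positive root $\alpha$ of $\fg$.
\end{enumerate}
\end{thm}
\begin{proof}
We have $\Ind_B^G\chi=\cF_B^G(M)$, where $M=U(\fg)\otimes_{U(\fb)}\chi^{-1}$ has highest weight $\mu=-\lambda$. Maps of admissible representations have closed image. So Theorem \ref{thmPS} and Proposition \ref{propcompact} give the first assertion, and show that (1) and (2) both say that $M$ is good.

Twisting $\chi$ by an algebraic character does not affect (3). It replaces $M$ by a subquotient of some $M\otimes W$, so by Lemma \ref{lemgood} it does not affect goodness either. We may therefore assume that no $a_\alpha=\langle\mu+\varrho,\alpha^\vee\rangle$ is a positive integer. Then $M$ is simple and $M^*$ is free of rank one over $U(\fn)$. Hence $M$ is good if and only if $\|S_\nu(\mu)^{-1}\|\le C^{|\nu|}$ for all $\nu$.

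Assume (3). Let $n_0$ be an integer in $[1,k]$ closest to $a_\alpha$. Then $|a_\alpha-n|\ge|n-n_0|$ for the other $n\in[1,k]$, so
\[\prod_{n=1}^k|a_\alpha-n|\ge|a_\alpha-n_0|\,|k!|\ge C^{-k}.\]
Thus $|\Delta_\nu(\mu)|\ge C^{-|\nu|}$, and $M$ is good by Lemma \ref{lemShap}.

Conversely, assume that $M$ is good. For $n\ge1$ put $\mu'=\mu-(a_\alpha-n)\alpha/2$. The matrix $S_{n\alpha}(\mu')$ is singular, and the entries of $S_{n\alpha}$ are integral polynomials of degree at most $Cn$. Therefore
\[C^{-n}\le\|S_{n\alpha}(\mu)^{-1}\|^{-1}\le\|S_{n\alpha}(\mu)-S_{n\alpha}(\mu')\|\le C^n|a_\alpha-n|,\]
which is (3).
\end{proof}

\begin{rem}\label{remSW}
$M$ is good if and only if $M^*$ is. So $\Kos(\cind_I^GM^*_\natural)\to\Ind_B^G\chi$ is a resolution exactly when (3) holds. This is the resolution by a completed dual Verma module about which \cite[Rem.~1.11]{SW} asks. It fails for suitable weights already for ${\rm SL}_2(\Q_p)$.
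\end{rem}

\section{Cuspidal representations}\label{seccusp}
This section proves Theorem \ref{introcusp}. Throughout, $V$ is admissible. For a facet $\sigma$ of the reduced building, let $G_\sigma$ be the parahoric subgroup, $\fg_\sigma$ its Lie lattice, and $G_\sigma(n)=\exp(p^n\fg_\sigma)$ for $n\ge2$.

\subsection{Jacquet modules at finite radius}\label{subsecJacquet}
Let $\alpha$ be a simple root of $G$ and $P=LN_P$ the corresponding standard maximal parabolic. Put $z=\xi(p)$, where $\xi$ is a positive multiple of the fundamental coweight of $\alpha$ that lies in the coroot lattice. Then $z$ is central in $L$ and contracts $N_P$.

\begin{dfn}\label{defcusp}
$V$ is \emph{cuspidal} if $\RHom_{z^\Z L'N_P}(V,Y)=0$ for every $\alpha$, every compact open subgroup $L'\subset L$, and every Banach representation $Y$ of $z^\Z L'$ which is continuous in operator norm. Here $N_P$ acts trivially on $Y$.
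\end{dfn}

We express this in terms of Banach spaces. Let $\tau$ be a facet of the standard apartment and let $H=G_\tau(n)$ with $n$ large. Put $N^0=N_P\cap G_\tau$, $L_H=L\cap H$ and $Q=N^0L_H$. Write $\log H=\bigoplus\mathfrak l_i$, where ${\rm Ad}(z)=p^i$ on $\mathfrak l_i$. For $0\le a\le j$ put
\[H_{a,j}=\exp\Big(\bigoplus_{i\ge0}p^a\mathfrak l_i\oplus\bigoplus_{i<0}p^{-ij}\mathfrak l_i\Big),\qquad H'_{a,j}=\exp\Big(\bigoplus_{i\ge0}p^{a-i}\mathfrak l_i\oplus\bigoplus_{i<0}p^{-ij}\mathfrak l_i\Big).\]
The exponents are subadditive in $i$ up to a constant independent of $a,j$, so these groups are uniform for $n$ large. The exponents are nonincreasing in $i$, so $Q$ normalizes the groups. We have $H_{0,0}=H$ and $z^{-1}H_{a,j}z=H'_{a,j+1}\subset H'_{a,j}$. Put $H'=H'_{0,0}$.

There are two maps from cochains of $N^0$ or $Q$ with values in $V^\vee_{H_{a,j}}$ to cochains with values in $V^\vee_{H'_{a,j}}$. The first is the natural map $\iota$, and the second is
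\[(uc)(g_1,\dots,g_q)=z^{-1}c(zg_1z^{-1},\dots,zg_qz^{-1}).\]
If $\sB$ is the algebra of functions on a closed disc or annulus centered at $0$, with coordinate $X$, put
\[\cJ_H(V,\sB)={\rm fib}\big(\iota-Xu:R\Gamma(N^0,V_H^\vee)\ho\sB\to R\Gamma(N^0,V_{H'}^\vee)\ho\sB\big).\]

\begin{lemma}\label{lemlevel}
Let $Y$ be of class $L_H$, with a bounded endomorphism $X$ commuting with $L_H$. Then the complex
\[\cJ_{a,j}(Y)={\rm fib}\big(\iota-Xu:R\Gamma(Q,V^\vee_{H_{a,j}}\ho Y)\to R\Gamma(Q,V^\vee_{H'_{a,j}}\ho Y)\big)\]
is independent of $(a,j)$. If $X$ is invertible, it is $\RHom_{z^\Z L_HN_P}(V,Y)$, where $z$ acts on $Y$ by $X^{-1}$.
\end{lemma}
\begin{proof}
By Lemma \ref{lemradius}(2), $\iota$ is a quasi-isomorphism and the two terms do not depend on $a$. Let $Z_j$ be their cohomology and $\pi:Z_{j+1}\to Z_j$ the transition map. Since $z^{-1}H_{a,j}z=H'_{a,j+1}$, there is $\tilde u:Z_j\to Z_{j+1}$ such that $Xu$ induces $\pi\tilde u$ on $Z_j$ and $\tilde u\pi$ on $Z_{j+1}$. The map $\pi$ identifies the kernel and cokernel of $1-\tilde u\pi$ with those of $1-\pi\tilde u$. This proves the independence.

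In the limit over $a=j\to\infty$ we get the fiber of $1-Xu$ on $R\Gamma(Q,V^\vee\ho Y)$. The group $z^\Z L_HN_P$ is the ascending HNN extension of $Q$ by $z$, and its action on the Bass-Serre tree gives the last claim.
\end{proof}

Resolve $V_H^\vee$ by finite free $D(N^0H;H)$-modules. Their $N^0$-homology is a sum of copies of $D_r(H\cap\overline P)$. So $R\Gamma(N^0,V_H^\vee)$ is represented by a complex of modules of class $L_H$, and likewise for $H'$. By Lemmas \ref{lemLazard}(1) and \ref{lemlevel}, for an annulus we obtain
\begin{equation}\label{eqJacquet}
\cJ_H(V,\sB)=\RHom_{z^\Z L_HN_P}(V,D_r(L_H)\ho\sB)[\dim L].
\end{equation}

\begin{prop}\label{propcusp}
If $V$ is cuspidal, then $\cJ_H(V,\sB)=0$ for all $\alpha,\tau$, all large $n$ and all discs. Conversely, this vanishing for a single $\tau$ implies that $V$ is cuspidal.
\end{prop}
\begin{proof}
The vanishing holds on annuli by \eqref{eqJacquet}. The map $\iota$ is a quasi-isomorphism by Lemma \ref{lemradius}(2), so the vanishing holds on a small disc by Lemma \ref{lemperturb}. Mayer-Vietoris gives all discs.

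Conversely, given $Y$, take $H$ so small that $Y$ is of class $L_H$, and a disc of radius larger than the norm of $z^{-1}$ on $Y$. Then $\cJ_{0,0}(Y)$ is the cone of $X-z^{-1}$ on $R\Gamma(L_H,\cJ_H(V,\sB)\ho Y)=0$. The cohomology for $L'$ is a direct summand of that for $L_H$.
\end{proof}

\subsection{Stabilizers at infinity}
Let $\sC$ be the closed Weyl chamber with apex the vertex fixed by $K$ and such that $t\sC\subset\sC$. It is a fundamental domain for $K$. We use the positive roots as nonnegative linear functions on $\sC$. For a facet $\sigma\subset\sC$ put $K_\sigma=K\cap G_\sigma$, so that $K_{z\sigma}\subset K_\sigma$. Fix a Banach representation $\cW$ of $K$ which is isometric and continuous in operator norm.

Let $\Sigma$ be a set of facets in $\sC\setminus z\sC$ of the form $\sigma=\lambda_\sigma\tau$ with $\lambda_\sigma\in T$, and put $\lambda_{z^k\sigma}=z^k\lambda_\sigma$. For $\sigma\in z^k\Sigma$ we identify $K_\sigma$ with
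\[\Theta_\sigma=\{(g,\lambda_\sigma^{-1}g\lambda_\sigma):g\in K_\sigma\}\subset\Gamma:=K\times G_\tau.\]
It acts on $Y=\cW\ho V_H^\vee$. For $k\ge1$ it lies in $\Gamma'=K\times(G_\tau\cap z^{-1}G_\tau z)$, which acts on $Y'=\cW\ho V_{H'}^\vee$. Consider the completed direct sums of continuous cochain complexes
\[Z_k=\widehat\bigoplus_{\sigma\in z^k\Sigma}C^\bullet(\Theta_\sigma,Y),\qquad Z'_k=\widehat\bigoplus_{\sigma\in z^k\Sigma}C^\bullet(\Theta_\sigma,Y').\]
We have the natural map $\iota:Z_k\to Z'_k$. We also have $u:Z_k\to Z'_{k+1}$, induced by $z^{-1}:V_H^\vee\to V_{H'}^\vee$ and by
\[\varphi:\Gamma'\to\Gamma,\qquad(g,g')\mapsto(g,zg'z^{-1}).\]

\begin{prop}\label{propinfinity}
Assume that $V$ is cuspidal, and let $R\in p^\Z$. For $k_0$ large, $\iota:Z_k\to Z_k'$ is a quasi-isomorphism for all $k\ge k_0$, and $\iota-u$ is a quasi-isomorphism on the spaces of sequences $(c_k)_{k\ge k_0}$ with $|c_k|R^k\to0$.
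\end{prop}
\begin{proof}
We treat $\iota-u$. The proof for $\iota$ is the same with $u$ omitted.

\emph{Step 1: the limit groups.} For $k\ge1$ and $\lambda=\lambda_\sigma$ we have the Iwahori decomposition $K_\sigma=(\lambda N^0\lambda^{-1})(L\cap K_\sigma)(\oN_P\cap K)$. As $k\to\infty$, the groups $\lambda N^0\lambda^{-1}$ and $\lambda^{-1}(\oN_P\cap K)\lambda$ shrink to $1$, uniformly in $\sigma\in z^k\Sigma$. Put
\[\Theta_\sigma^\infty=\{(l\bar n,\ n\lambda^{-1}l\lambda):\ n\in N^0,\ l\in L\cap K_\sigma,\ \bar n\in\oN_P\cap K\}.\]
This group is unchanged under $\sigma\mapsto z\sigma$. For $k$ large, uniformly in $\sigma$, the groups $\Theta_\sigma$ and $\Theta_\sigma^\infty$ have the same image in any given finite quotient of $\Gamma$.

The statement holds with $\Theta_\sigma^\infty$ in place of $\Theta_\sigma$. Indeed $\Theta_\sigma^\infty=N^0\rtimes\overline\Theta_\sigma$, where $\overline\Theta_\sigma$ is the subgroup $n=1$, and $\varphi$ is the identity on $\overline\Theta_\sigma$. The bar resolution of $\Theta^\infty_\sigma$ is homotopy equivalent over $\Z_p[[\Theta^\infty_\sigma]]$ to the tensor product of the bar resolutions of the two factors. So the fiber of $\iota-u$ is quasi-isomorphic to the total complex of a first quadrant double complex with columns
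\[\Big(\widehat\bigoplus_\sigma C(\overline\Theta_\sigma^{\,q},\cW)\Big)\ho\cJ_H(V,\sB),\qquad q\ge0,\]
where $\sB$ corresponds to the disc of radius $R$. The columns are exact by Proposition \ref{propcusp}.

\emph{Step 2: analytic cochains.} Continuous cochains do not vary continuously with the group in operator norm, so we replace them. Let $\Gamma_m=K(m)\times G_\tau(m)$. Fix $m$ so large that $\Gamma_m\subset\Gamma'$ and $\|h-1\|\le r$ on $Y$ and $Y'$ for $h\in\Gamma_m$. Let $\Theta$ be one of the groups $\Theta_\sigma,\Theta_\sigma^\infty$. It is the intersection of $\Gamma$ with an algebraic subgroup. So $\Theta_m=\Theta\cap\Gamma_m$ is uniform, and an ordered basis of it extends to one of $\Gamma_m$. Thus $A(\Theta)=D(\Theta;\Theta_m)$ embeds isometrically in $D(\Gamma;\Gamma_m)$.

Let $C^q_{\rm an}(\Theta,Y)$ be the space of bounded maps $A(\Theta)^{\ho q}\to Y$, with the bar differential. We claim that the natural map $C_{\rm an}^\bullet\to C^\bullet$ is a homotopy equivalence, with bounds in each degree that do not depend on $\Theta$. The bar resolutions of $A(\Theta)$ and $\Z_p[[\Theta]]$ are free over $D_r(\Theta_m)$ and $\Z_p[[\Theta_m]]$, and have contracting homotopies of norm one. Compare each with Lazard's resolution for $\Theta_m$. By Lemma \ref{lemLazard}(1), the usual inductive construction gives comparison maps and homotopies whose norms are bounded in terms of the degree. This proves the claim for $\Theta_m$-equivariant cochains. Then average over $\Theta/\Theta_m$, whose order divides $[\Gamma:\Gamma_m]$.

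So we may use $C^\bullet_{\rm an}$ in the statement and in Step 1. The same comparison shows that only degrees at most $\dim G+1$ can carry cohomology.

\emph{Step 3: perturbation.} Let $\delta>0$. For $k$ large, Step 1 lets us choose coset representatives $\gamma$ and ordered bases $(h_i)$ for $\Theta_\sigma$ and $\Theta_\sigma^\infty$ which are as close to each other as we like. Matching the monomials $\gamma\mathbf b^\beta$ gives a linear isometry $\theta:A(\Theta^\infty_\sigma)\to A(\Theta_\sigma)$ that respects the augmentations. Replace the factors of a monomial one at a time. By the ultrametric inequality, for $k$ large and uniformly in $\sigma$, the element $\theta(x)-x$ has norm at most $\delta\|x\|$, both in $D(\Gamma;\Gamma_m)$ and as an operator on $Y$ and $Y'$. The map $\varphi$ sends the groups $\Theta_m$ into $\Gamma_m$, since $\fg_{z\sigma}\cap{\rm Lie}(K)\subset\fg_\sigma$. So the same argument gives $\|\varphi\theta(x)-\varphi(x)\|\le\delta\|x\|$.

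Hence $\theta$ respects products, actions and $\varphi$ up to $\delta$. It therefore identifies the fiber of $\iota-u$ with the complex of Step 1, with the differential changed by an operator of norm at most $C\delta$. The complex of Step 1 is exact, and up to scaling it does not depend on $k_0$. Lemma \ref{lemperturb} finishes the proof.
\end{proof}

\subsection{The duality}
Let $Z_1\simeq\Z^{d_Z}$ be a cocompact discrete subgroup of the center, and let $\omega$ be a character of $Z_1$. Let $G^\circ$ be the subgroup generated by the parahoric subgroups. Then $G^\circ\times Z_1$ has finite index in $G$.

The space $\cS(Z_1)$ is the ring of analytic functions on the torus of characters of $Z_1$. Hence $\RHom_{Z_1}(\omega,\cS(G))=\cS(G,\omega)[-d_Z]$, where $\cS(G,\omega)$ consists of the $\omega$-equivariant functions that decrease rapidly on each coset of $G^\circ$. Embed it in the space of all continuous $\omega$-equivariant functions. For complexes of representations on which $Z_1$ acts by $\omega$, we get a natural map
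\begin{equation}\label{eqcompare}
\D^\infty(V)\longrightarrow V^\vee[-d_Z].
\end{equation}

\begin{thm}\label{thmcusp}
If $V$ is admissible and cuspidal and has a central character, then \eqref{eqcompare} induces an isomorphism $\D(V)\simeq\DST(V)[-d_Z]$.
\end{thm}
\begin{proof}
By Shapiro's lemma, \eqref{eqcompare} is up to shift the map
\[R\Gamma(G^\circ,V^\vee\ho\cS(G^\circ))\to R\Gamma(G^\circ,C(G^\circ,V^\vee)).\]
We compute both sides with the cellular chain complex of the building. The coefficients are coinduced for each parahoric subgroup. So the target is the complex of all $V^\vee$-valued cellular cochains $c$, and the source is the subcomplex where $g\mapsto g^{-1}c(g\tau)$ decreases rapidly for each facet $\tau$. It suffices to show that the inclusion becomes a quasi-isomorphism under $R\Gamma(K,-\ho\cW)$, for $\cW=\cC^h(K)$.

Write each facet of $\sC$ as $\sigma=\lambda_\sigma\tau$, with $\lambda_\sigma$ in the coroot lattice evaluated at $p$ and $\tau$ in a fixed finite set of representatives. For a set $J$ of simple roots, let $\cK_J(\sC)$ be the total complex of families
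\[c_\sigma\in C^\bullet(K_\sigma,\cW\ho V^\vee),\qquad\sigma\subset\sC,\]
subject to the following condition. Each continuous seminorm of $(1\otimes\lambda_\sigma^{-1})c_\sigma$ decreases faster than any exponential, on every set of facets where the simple roots outside $J$ are bounded. By Shapiro's lemma for $K_\sigma\subset K$, our source is $\cK_J(\sC)$ with $J$ the set of all simple roots, and our target is $\cK_\emptyset(\sC)$. So it is enough to show, for $\alpha\in J$, that
\[\mathcal Q(\sC)={\rm cone}\big(\cK_J(\sC)\to\cK_{J\setminus\{\alpha\}}(\sC)\big)\]
is acyclic. There are two maps $\iota,u:\mathcal Q(\sC)\to\mathcal Q(z\sC)$, given by $(\iota c)_\sigma=c_\sigma$ and $(uc)_\sigma=c_{z^{-1}\sigma}|_{K_\sigma}$. We show that $\iota-u$ is both null-homotopic and a quasi-isomorphism.

For $\sigma\subset z\sC$, consider the smallest intersection of closed half-apartments that contains $\sigma$ and $z^{-1}\sigma$. It is a contractible subcomplex of $\sC$, of bounded diameter, and $K_\sigma$ fixes it pointwise. These subcomplexes carry an integral homotopy between the chain maps $\sigma\mapsto\sigma$ and $\sigma\mapsto z^{-1}\sigma$. It induces a homotopy between $\iota$ and $u$ which preserves the decay conditions.

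To see that $\iota-u$ is a quasi-isomorphism, we filter by cellular degree and treat one $\tau$ at a time. Products are exact, so we may also fix the values of the simple roots outside $J$ at the barycenter of $\sigma$. The remaining facets are the $z^k\Sigma$, $k\ge0$, for a set $\Sigma$ as in Proposition \ref{propinfinity}. The cone of $\iota-u$ is then the derived limit, over $H$ and over exponential weights, of the total complexes of the squares
\[\begin{array}{ccc}
\widehat\bigoplus^{R}_{k\ge0}Z_k&\xrightarrow{\ \iota-u\ }&\widehat\bigoplus^R_{k\ge1}Z'_k\\[2pt]
\downarrow&&\downarrow\\[2pt]
\prod_{k\ge0}Z_k&\xrightarrow{\ \iota-u\ }&\prod_{k\ge1}Z'_k.
\end{array}\]
Here $\widehat\bigoplus^R$ means that $|c_k|R^k\to0$, and the weights along $\Sigma$ have been absorbed by rescaling. Removing the terms with $k<k_0$ does not change the cohomology of the total complex. For $k_0$ large, the upper map is then a quasi-isomorphism by Proposition \ref{propinfinity}. The lower map is one as well, since it is triangular with the quasi-isomorphisms $\iota$ on the diagonal. So each total complex is acyclic, and so is the derived limit.
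\end{proof}

\section{The case of $\GL_2(\Q_p)$}\label{secGL2}
In this section we show that an irreducible representation of $\GL_2(\Q_p)$ is either cuspidal or a constituent of a principal series, and we deduce Theorem \ref{introGL2}. We enlarge $E$ when necessary.

\subsection{Maps out of principal series}
The first lemma holds for any $G$. The lifting of $U$ to a resolution in its proof follows Ash-Stevens \cite{AS}.

\begin{lemma}\label{lemSerre}
For $V$ admissible and $M\in\cO^B$, the complex $\RHom_G(\cF_B^G(M),V)$ has finite-dimensional cohomology, and its dual is
\[\RHom_G\big(V,\DST\cF_{\oB}^G(M^*)\big)[d+\dim G].\]
\end{lemma}
\begin{proof}
By Proposition \ref{propcompact} the complex is $\Kos(R\Gamma(I,M_\natural\otimes V))[-d]$. We claim that the cone of $1-U$ on $R\Gamma(I,\cW\otimes V)$ has finite-dimensional cohomology and is the same for $\cW=M_\natural$ and $\cW=M_\sharp$.

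Granting this, the Koszul complexes have the same two properties, because $1-U$ is null-homotopic on them. By Poincar\'e duality for $I$ and Proposition \ref{propcompact}, our complex is then
\[\Kos(\cind_I^GM_\sharp)\otimes_G^LV[-d-\dim G]=\cF_{\oB}^G(M^*)\otimes_G^LV[-d-\dim G].\]
Dualizing and using the adjunction for $R\la$ gives the lemma.

To prove the claim, put $I_\pm=I\cap t^{\pm1}It^{\mp1}$. Choose a uniform $H''\subset I_-$, open and normal in $I$, such that both models are of class $H''$. Then choose such an $H\subset I_+\cap H''\cap tH''t^{-1}$. Let $F_\bullet$ be a resolution of $V_H^\vee$ by finite free $D(I;H)$-modules. We have
\[R\Gamma(I,\cW\otimes V)=\Hom_{D(I;H)}(F_\bullet,\cW).\]
Indeed $\cW\otimes V=\varinjlim_{r'}\Hom(V^\vee_{r'},\cW)$, and by the proof of Lemma \ref{lemradius}(1) each $D_r(H)\otimes_H(P_\bullet\otimes V_{r'}^\vee)$ is a resolution of $V_H^\vee$ by projective Banach modules.

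The operator $U$ is restriction to $I_+$, followed by $t^{-1}$ and by the trace from $I_-$. After base change to $D(I_-;H'')$, both $F_\bullet$ and its conjugate by $t^{-1}$ are free resolutions of $V^\vee_{H''}$. Choose a homotopy equivalence between them. Then $U$ is represented on each term $\cW^a$ by a matrix whose entries are finite sums of operators $\delta t^{-1}\delta'$, with $\delta,\delta'$ in the distribution algebras and independent of $\cW$. This operator is compact by \eqref{eqcontract}.

By Riesz theory, each term is the direct sum of a finite-dimensional space on which $1-U$ is nilpotent and a space on which it is invertible. The map $M_\natural^a\to M_\sharp^a$ is injective with dense image. So it identifies the finite-dimensional summands, which proves the claim.
\end{proof}

From now on $G=\GL_2(\Q_p)$. If $M^*$ is a Verma module, then $\pi=\DST\cF_{\oB}^G(M^*)[1]$ is a principal series, and every principal series arises in this way. Lemma \ref{lemSerre} reads
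\begin{equation}\label{eqSerre}
\Ext^i_G(\cF_B^G(M),V)^\vee=\Ext_G^{5-i}(V,\pi).
\end{equation}

\subsection{Representations of finite length}
We use the notation of \S\ref{subsecJacquet} with $P=B$ and $L=T$.

\begin{lemma}\label{lemrankone}
Let $V$ be admissible, with central and infinitesimal characters, and let $\sB$ correspond to a disc. Then $\cJ=\cJ_H(V,\sB)$ has finite-dimensional cohomology, concentrated in degrees $1$ and $2$, on which $X$ is invertible. If $H^1(\cJ)\ne0$, then $\Hom_G(V,\pi)\ne0$ for some principal series $\pi$. If $H^2(\cJ)\ne0$, then $\Ext_G^5(V,\pi)\ne0$ for some principal series $\pi$.
\end{lemma}
\begin{proof}
Since $\dim N=1$, the cohomology lies in degrees $0,1,2$. As $\iota$ is a quasi-isomorphism, $X$ acts invertibly on it. Looking at the lowest coefficient of a power series shows that $H^0(\cJ)=0$.

We have $H^*(N^0,-)=H^*(\fn,-)^{N^0}$ on locally analytic representations. By the theorem of Casselman-Osborne \cite{CO}, $H^*(\cJ)$ is therefore killed by an ideal of finite codimension in $U(\mathfrak t)$. The algebra $D_r(T_H)$ is affinoid, so it acts through a finite-dimensional quotient.

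For a character $\chi_0$ of class $T_H$, consider $\cJ(\chi_0)=R\Gamma(T_H,\cJ\otimes\chi_0)=\cJ_{0,0}(\chi_0\otimes\sB)$. Compute it with Lazard's resolution for the uniform group $Q$. For $j$ large, the maps $V^\vee_{H_{j,j}}\to V_H^\vee$ and $V^\vee_{H'_{j,j}}\to V_{H'}^\vee$ are compact. So the quasi-isomorphism $\cJ_{j,j}\to\cJ_{0,0}$ of Lemma \ref{lemlevel} is completely continuous over $\sB$ in each degree. By Kiehl's finiteness theorem \cite[\S2]{Kie}, $H^*(\cJ(\chi_0))$ is finite over $\sB$. It is finite-dimensional because $X$ is invertible on it. Now
\[H^1(\cJ(\chi_0))=(H^1(\cJ)\otimes\chi_0)^{T_H},\qquad H^4(\cJ(\chi_0))=(H^2(\cJ)\otimes\chi_0)_{T_H}.\]
So $H^1(\cJ)$ has finite-dimensional socle and $H^2(\cJ)$ has finite-dimensional cosocle. As modules over a finite-dimensional algebra, both are then finite-dimensional.

If $H^1(\cJ)\neq0$, then for some $\chi_0$ and some $x\ne0$ the derived fiber of $\cJ(\chi_0)$ at $X=x$ has nonzero $H^0$. If $H^2(\cJ)\ne0$, such a fiber has nonzero $H^4$. By Lemma \ref{lemlevel} the fiber is $\RHom_{z^\Z T_HN}(V,\chi)$ for a character $\chi$. The quotient $B/z^\Z T_HN$ is the product of $\Z$ and a finite abelian group. So for a suitable extension of $\chi$ to $T$ we get $\Hom_B(V,\chi)\ne0$, respectively $\Ext^5_B(V,\chi)\ne0$. We conclude by Frobenius reciprocity.
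\end{proof}

\begin{prop}\label{propdichotomy}
An absolutely irreducible admissible representation $V$ is either a constituent of a principal series or cuspidal. In the second case all the $H^i(\DST V)$ are cuspidal.
\end{prop}
\begin{proof}
By Schur's lemma \cite{DS}, $V$ has central and infinitesimal characters. Suppose that $V$ is not cuspidal. By Proposition \ref{propcusp}, Lemma \ref{lemrankone} and \eqref{eqSerre}, there is a nonzero map $V\to\pi$ or $\cF_B^G(M)\to V$. This proves the first assertion.

Let $V$ be cuspidal and put $W=\DST V$. By \eqref{eqSerre}, $\RHom_G(\cF_B^G(M),V)=0$ if $M^*$ is a Verma module. Every simple $M^*$ has a resolution by at most two Verma modules, so this holds for all $M$. Hence for every principal series $\pi$,
\[\RHom_G(W,\DST\pi)=\RHom_G(\pi,\DST W)=\RHom_G(\pi,V)=0.\]
That is, $\RHom_B(W,\chi)=0$ for all characters $\chi$.

For an annulus, define $\cJ_H(W,\sB)$ by \eqref{eqJacquet}. Lemma \ref{lemrankone} applies to each $H^i(W)$. After restricting from a disc to the annulus, we see that the spectral sequence
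\[H^q(\cJ_H(H^{-i}W,\sB))\Rightarrow H^{q+i}(\cJ_H(W,\sB))\]
has finite-dimensional terms in two adjacent columns. So it degenerates. If the abutment were nonzero, its lowest cohomology group would produce a $\chi$ with $\RHom_B(W,\chi)\ne0$, as in Lemma \ref{lemrankone}. Thus $\cJ_H(H^iW,\sB)=0$ on all annuli. It then vanishes on all discs, and Proposition \ref{propcusp} applies.
\end{proof}

\begin{thm}\label{thmGL2}
Let $V$ be an admissible locally analytic representation of $\GL_2(\Q_p)$ of finite length. Then $\D(V)$ is bounded with admissible cohomology, and $\eta_V:V\to\D\D(V)$ is an isomorphism.
\end{thm}
\begin{proof}
Both properties define thick subcategories and can be checked after enlarging $E$. By \cite{DS} we may assume that $V$ is absolutely irreducible. If $V$ is cuspidal, then $\D V=\DST V[-1]$ by Theorem \ref{thmcusp}. That theorem also applies to the cohomology of $\DST V$, by Proposition \ref{propdichotomy}. Since \eqref{eqcompare} is natural, we get $\D\D V\simeq\DST\DST V\simeq V$, and Lemma \ref{lembidual} applies.

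Otherwise $V$ is a constituent of a principal series. By \cite{ST02} it is either some $\cF_B^G(M)$, or the tensor product of a finite-dimensional representation with $\mathbf 1$ or with the smooth Steinberg representation ${\rm St}$. The two reducible smooth principal series give maps $\mathbf 1\to{\rm St}[1]\to\mathbf 1[2]$, whose cones are shifts of representations $\cF_B^G(M)$. The composite is zero, because smooth representations of ${\rm PGL}_2(\Q_p)$ have no $\Ext^2$. So $\mathbf 1$ and ${\rm St}$ lie in the thick subcategory of Theorem \ref{thmPS}. The same holds after tensoring with a finite-dimensional representation.
\end{proof}

\subsection{The $p$-adic local Langlands correspondence}
Let $\rho$ be a two-dimensional representation of ${\rm Gal}(\overline\Q_p/\Q_p)$ over $E$ which is not trianguline over any finite extension of $E$. Let $\Pi=\Pi(\rho)$, normalized to have central character $\omega=\varepsilon^{-1}\det\rho$. Put $V=\Pi^{\la}$ and $\check V=V\otimes(\omega^{-1}\circ\det)=\Pi(\rho^\vee\otimes\varepsilon)^{\la}$. We use the following known results.
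\begin{enumerate}
\item[(i)] $\Pi$ is irreducible, infinite-dimensional and residually of finite length. There is an exact sequence $0\to\check V^\vee\to D_{\rm rig}(\rho)\boxtimes\mathbf P^1\to V\to0$, which is a union of exact sequences of Fr\'echet representations of a compact open subgroup \cite{Col10,CD}.
\item[(ii)] $(V^\vee)^N=0$ \cite{Dos}.
\item[(iii)] $V$ is either irreducible, or of length two with socle a twist of a locally algebraic representation with supercuspidal smooth part \cite{Col19}.
\item[(iv)] Irreducible admissible mod $p$ representations of $G$ have canonical dimension at most one \cite[\S5]{Koh}.
\end{enumerate}

\begin{thm}\label{thmLL}
The representation $V$ is cuspidal, and $\D(V)\simeq\check V[-2]$.
\end{thm}
\begin{proof}
A constituent of a principal series embeds in a principal series, so it has a nonzero $N$-invariant functional. By (ii) and (iii), no constituent of $V$ has one. Hence $V$ is cuspidal by Proposition \ref{propdichotomy}. By Theorem \ref{thmcusp} and symmetry, it remains to show that $\DST\check V\simeq V[-1]$.

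By (i) and (iv), $\Pi^\vee$ has grade $3$ over $\Lambda=E\otimes\Z_p[[K]]$. Its largest submodule of grade $4$ is finite-dimensional and $G$-stable, hence zero. So $\Ext^j_\Lambda(\Pi^\vee,\Lambda)=0$ for $j\ne3$. We have $V^\vee=D(K)\otimes_\Lambda\Pi^\vee$, and $D(K)$ is flat over $\Lambda$ \cite[Thm.~5.2, 7.1]{ST03}. By \eqref{eqST}, $\DST V$ and its twist $\DST\check V$ are concentrated in degree $1$.

The space $D_{\rm rig}(\rho)\boxtimes\mathbf P^1$ has no nonzero locally analytic vector. Indeed $\fn$ acts on $D_{\rm rig}(\rho)$ through $\log(1+T)$, which is unbounded near the boundary of the unit disc. So such a vector and all its translates restrict to zero on $\Z_p$. The sequence in (i) therefore gives an injection $V\to H^1(\DST\check V)$.

For $H$ small we obtain a surjection $\Ext^3_{D_r(H)}(\check V_H^\vee,D_r(H))\to V_H^\vee$. The ring $D_r(H)$ is Auslander regular \cite[\S8]{ST03}. So modules of grade $3$ have finite length modulo modules of grade $4$, and $\Ext^3$ preserves this length. Twisting by $\omega\circ\det$ preserves it too. Hence the kernel of the surjection has grade at least $4$. It is zero because the source is pure of grade $3$.
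\end{proof}

\end{document}
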